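\documentclass[12pt,twoside,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rmq}{Remark}[section]
\numberwithin{equation}{section}

\title{Gaussian distribution of $\GL(2)$ Fourier coefficients\\ in arithmetic progressions to large moduli}
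\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a central limit theorem for the sums of the Hecke eigenvalues $a(n)$, $n\leq X$, over the residue classes modulo almost every prime $q=X^{1-o(1)}$. Earlier Gaussian laws required $q=X^{1/2+o(1)}$. Ours holds as soon as the progressions have $(\log X)^{1/2+\eps}$ terms, and the exponent $1/2$ is best possible. For the divisor function the critical exponent is $8\log 2-3$. The main tool is that convolution with a short sequence raises the order of Gowers uniformity by one, with polynomial bounds.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Fluctuations of arithmetic functions}

The Barban--Davenport--Halberstam theorem measures the error in the prime number theorem for a typical residue class to a typical large modulus. Its refinements identify the variance of this error, and Hooley \cite{Hooley} conjectured that the underlying fluctuations are Gaussian. Both questions, about the size and about the law of the fluctuations, can be asked for other arithmetic sequences.

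For the Hecke eigenvalues $a(n)$ of a fixed cusp form, the size is well understood. Put
\[
A(X,q)=\sum_{b=1}^q\Big|\sum_{\substack{n\leq X\\ n\equiv b[q]}}a(n)\Big|^2 .
\]
After Blomer \cite{Blomer} had obtained $A(X,q)\ll X^{1+\eps}$, Lau and Zhao \cite{LauZhao} found an asymptotic formula for $X^{1/2}<q<X$. Montaigu \cite{Montaigu} sharpened it, and for prime $q$ his result reads
\begin{equation}\label{variance}
A(X,q)=cX+O\big(q^{-1}X^{3/2}+q^{5/54}X^{47/54+\eps}+q^{1/2}X^{1/2}\big),
\end{equation}
where $c>0$ is the mean value of $a(n)^2$. The same papers treat the divisor function $\tau$. See \cite{SunZhang} for isobaric coefficients.

Much less is known about the law. Fouvry, Ganguly, Kowalski and Michel \cite{FGKM} proved that smoothed sums of $a(n)$ or $\tau(n)$ over the classes modulo a prime $q$ become Gaussian when
\[
q^2/X\to\infty\qquad\text{and}\qquad q=X^{1/2+o(1)} .
\]
Kowalski and Ricotta \cite{KR} extended this to $\GL(N)$, and Lester and Yesha \cite{LY} gave complementary results. All these works apply the Voronoi formula, which for $\GL(2)$ produces a sum of $q^2/X$ Kloosterman sums. Its moments of every order can be computed only when it has $q^{o(1)}$ terms.

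We study the other end of the range, which is the setting of the Barban--Davenport--Halberstam theorem. There the dual sum is far longer than the original one. If the progressions have about $L$ terms, the $j$-th moment is made of the correlations
\begin{equation}\label{correlation}
\sum_n a(n)a(n+l_2q)\cdots a(n+l_jq),\qquad |l_i|\leq L,
\end{equation}
in which one has to save more than $L^{j/2}$. On average over $q$, such correlations are controlled by Gowers norms \cite{Gowers,GreenTao}. The general results on multiplicative functions \cite{FH,Matthiesen} are qualitative, and to our knowledge no saving of the required strength is available for $a(n)$ and all $j$.

\subsection{Statement of the main results}

Let $f$ be a primitive holomorphic cusp form for $\SL_2(\Z)$, with Hecke eigenvalues normalized so that $|a(n)|\leq\tau(n)$. For a real sequence $u$ define
\[
\Delta_u(q,b)=\sum_{\substack{n\leq X\\ n\equiv b[q]}}u(n)-\frac1q\sum_{n\leq X}u(n),\qquad
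\sigma_u^2=\frac1X\sum_{n\leq X}u(n)^2,\qquad
Z_u(q,b)=\frac{\Delta_u(q,b)}{\sigma_u\sqrt{X/q}} .
\]
For $u=a$ the subtracted mean is negligible and $\sigma_a^2\to c$, so this is the normalization dictated by \eqref{variance}. The distance from the Gaussian law is
\[
D_u(q)=\sup_{z\in\R}\bigg|\frac1q\#\{b\bmod q: Z_u(q,b)\leq z\}-\frac1{\sqrt{2\pi}}\int_{-\infty}^ze^{-t^2/2}\dd t\bigg| .
\]
We write $\E_q$ for the average over the primes $Q<q\leq 2Q$, and $\E_b$ for the average over $b$ modulo $q$.

\begin{thm}\label{thcusp}
Let $\eps>0$. There are $\delta>0$ and $X_0$, depending on $f$ and $\eps$, such that the following holds for $X\geq X_0$.
\begin{enumerate}
\item If $X^{1-\delta}\leq Q\leq X(\log X)^{-1/2-\eps}$, then $\E_qD_a(q)\leq\eps$.
\item If $X(\log X)^{-1/2+\eps}\leq Q\leq X/2$, then $\E_q\E_b|Z_a(q,b)|\leq(\log X)^{-\delta}$.
\end{enumerate}
\end{thm}

\begin{rmq}
In particular, if $(\log X)^{1/2+\eps}\leq X/Q=X^{o(1)}$, then $Z_a(q,\cdot)$ tends in law to a standard Gaussian for all but $o(Q/\log Q)$ primes $Q<q\leq2Q$. Part 1 also gives information in a fixed power range. For instance, there is $\delta>0$ such that for $X^{1-\delta}\leq Q\leq X/\log X$ and $X$ large, the sums take each sign on at least $49\%$ of the classes for at least $99\%$ of the prime moduli.
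\end{rmq}

\begin{rmq}
The transition at $X/q=(\log X)^{1/2}$ cannot be seen in \eqref{variance}, which gives $A(X,q)\sim cX$ on both sides of it. The mean value of $a(n)^2$ comes from the integers with $a(n)^2=(\log X)^{1/2+o(1)}$. These have density $(\log X)^{-1/2+o(1)}$, so a shorter progression usually misses them. The same mechanism is familiar for sums of independent random exponentials \cite{BBM}.
\end{rmq}

For the divisor function we have $\sigma_\tau^2\sim\pi^{-2}(\log X)^3$, and the critical exponent changes.

\begin{thm}\label{thdivisor}
Both parts of Theorem \ref{thcusp} hold with $a$ replaced by $\tau$ and the exponent $1/2$ replaced by $8\log2-3=2.545\ldots$
\end{thm}

The proof also covers the M\"obius function under the hypothesis
\begin{equation}\label{hypo}\tag{$H$}
\text{there is $\sigma_0<1$ such that no Dirichlet $L$-function vanishes for $\Re(s)>\sigma_0$.}
\end{equation}
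A proof of \eqref{hypo} with $\sigma_0=7/8$ is given in the recent preprint \cite{OpenAI}. Theorems \ref{thcusp} and \ref{thdivisor} do not use it.

\begin{thm}\label{thmobius}
Under \eqref{hypo}, part 1 of Theorem \ref{thcusp} holds with $a$ replaced by $\mu$ and the exponent $1/2$ replaced by $0$.
\end{thm}

When $X/Q$ is at most a power of $\log X$, the M\"obius case is also within reach of the Gowers norm bounds that follow from \cite{Leng,LSS}.

\begin{rmq}
One expects an exact Gaussian limit for every prime $q\asymp X^\theta$, for each fixed $1/2<\theta<1$. We do not prove this. Our theorems allow exceptional moduli, and the bound for $\E_qD_u(q)$ tends to zero only as $\theta\to1$.
\end{rmq}

\subsection{Sketch of the proof}

We never estimate \eqref{correlation} for the sequence $a(n)$ itself. Put $L=X/Q$. By a form of the large sieve for prime moduli, a change in the sequence which is small in mean square has little effect on the law of $Z_a$, provided the major arcs are under control. It is therefore enough to find some sequence $g$, close to $a$ in mean square, whose Gowers norms are smaller than a large power of $1/L$.

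The construction rests on Proposition \ref{raise}. If $\alpha$ is supported on primes of size $R$, then up to logarithms
\[
\|\alpha*\beta\|_{U^{s+1}}\ll R^{-\nu}+R^{C}\|\beta\|_{U^s}^{\nu}
\]
for the normalized norms. The proof is elementary and uses neither the inverse theorem nor nilsequences. It can be viewed as a Gowers norm version of the Daboussi--K\'atai criterion \cite{Katai}, and is in the spirit of the degree lowering of Peluse and Prendiville \cite{PP}.

The loss $R^C$ forces us to use a much larger $R$ each time the order drops. This is affordable, because the integers without a prime factor in each of several prescribed ranges contribute little to the mean square. That device comes from Matom\"aki and Radziwi\l\l\ \cite{MR}, and we implement it with Tur\'an--Kubilius weights. For the $U^2$ norm we use Wilton's bound.

To reach the critical exponent we must also remove the large values of $a(n)$. We do this by looking only at the part of $n$ made of small primes. The truncated sequence is then the convolution of $a$ with a sequence supported on smooth numbers, so Wilton's bound still applies.

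Section \ref{prelim} contains the standard inputs, the large sieve and the convolution estimate. Theorems \ref{thcusp} and \ref{thmobius} are proved in Section \ref{cusp}, and Theorem \ref{thdivisor} in Section \ref{divisor}.

\bigbreak\noindent
\textbf{Notations.} Throughout, $X=LQ$ and $2\leq L\leq X^{1/1000}$. We write $e(x)=e^{2\pi ix}$ and $\widehat v(\theta)=\sum_{n\leq X}v(n)e(n\theta)$. The distance from $x$ to $\Z$ is $\|x\|$. Dirichlet convolution is denoted by $*$, its unit by $\iota$, and the inverse of $u$ by $u^{-1}$. The $k$-fold divisor function is $\tau_k$. The letter $p$ without a subscript denotes a prime.

\section{Preliminaries and background}\label{prelim}

\subsection{Standard analytic and modular tools}

For $s>0$ put
\[
m_a(s)=\frac2\pi\int_0^\pi|2\cos\theta|^{2s}\sin^2\theta\dd\theta=\frac{\Gamma(2s+1)}{\Gamma(s+1)\Gamma(s+2)},\qquad m_\tau(s)=4^s,\qquad m_\mu(s)=1 .
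\]

\begin{lemma}\label{basic}
Let $u\in\{a,\tau,\mu\}$ and $m=m_u$. Then $u$ is real and multiplicative, and $|u|,|u^{-1}|\leq\tau$. There is $c_u>0$ such that, as $x\to\infty$ with $s>0$ fixed,
\begin{gather*}
\sum_{n\leq x}u(n)^2\sim c_ux(\log x)^{m(1)-1},\\
\sum_{p\leq x}\frac{u(p)^2}p=m(1)\log\log x+O(1),\qquad
\sum_{p\leq x}\frac{|u(p)|^{2s}}p\sim m(s)\log\log x .
\end{gather*}
\end{lemma}

\begin{proof}
This is classical for $\tau$ and $\mu$. For $a$ it follows from Deligne's bound, Rankin--Selberg theory (see \cite[Chapter 5]{IK}) and the Sato--Tate law \cite{BLGHT}.
\end{proof}

The critical exponent is $\kappa_u=m'(1)-m(1)+1$. Thus
\begin{equation}\label{kappa}
m(1+t)-1-(1+t)(m(1)-1)=\kappa_ut+O(t^2)\qquad(|t|\leq 1/2),
\end{equation}
and one computes $\kappa_a=1/2$, $\kappa_\tau=8\log2-3$ and $\kappa_\mu=0$.

\begin{lemma}\label{wilton}
Let $u=a$, or let $u=\mu$ and assume \eqref{hypo}. There is $\nu_0>0$ such that $\sum_{n\leq x}u(n)e(n\theta)\ll x^{1-\nu_0}$, uniformly in $\theta\in\R$.
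\end{lemma}

\begin{proof}
For $a$ this follows from Wilton's bound $O(x^{1/2}\log 2x)$. For $\mu$ it is the theorem of Baker and Harman \cite{BH}.
\end{proof}

\begin{lemma}\label{henriot}
Fix $j,C\geq1$. Let $H$ be multiplicative with $0\leq H\leq\tau^C$, and let $k_1,\dots,k_j\in[0,X]$ be distinct integers. Then
\[
\sum_{n\leq X}\prod_{i=1}^jH(n+k_i)\ll X(\log\log X)^{O(1)}\bigg(\frac1{\log X}\exp\sum_{p\leq X}\frac{H(p)}p\bigg)^j .
\]
\end{lemma}

\begin{proof}
The terms $n\leq X^{1/2}$ are negligible. On the remaining dyadic ranges, apply the bound of Nair and Tenenbaum \cite{NT}, in the form given by Henriot \cite{Henriot}, to the polynomial $\prod(n+k_i)$. That form is uniform in the discriminant $D$, which enters through a factor at most $\prod_{p\mid D}(1+1/p)^{O(1)}$. Here $0<|D|\leq X^{O(1)}$, so this factor is $(\log\log X)^{O(1)}$.
\end{proof}

We next recall the Gowers norms \cite{Gowers}. For a finitely supported function $v$ on $\Z$ or $\Z^2$ put $\partial_hv(n)=v(n)\overline{v(n+h)}$. For a tuple $h=(h_1,\dots,h_s)$ put $\partial_h=\partial_{h_1}\cdots\partial_{h_s}$. On $\Z$ we define
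\[
\|v\|_{U^s}^{2^s}=\sum_{n\in\Z}\sum_{h\in\Z^s}\partial_hv(n),\qquad
\|v\|_{s,Y}=Y^{-(s+1)/2^s}\|v\one_{[1,Y]}\|_{U^s}.
\]
For $s\geq2$, $\|\cdot\|_{U^s}$ is a norm, and it is invariant under $v(n)\mapsto v(n)e(n\theta)$. If the $2^s$ copies of $v$ in the definition are replaced by different functions, the sum is at most the product of their $U^s$ norms. This is the Gowers--Cauchy--Schwarz inequality.

\begin{lemma}\label{neumann}
Let $K\geq2$ and $1\leq j\leq K$. Let $g$ be supported in $[1,X]$, and let $l_1=0,l_2,\dots,l_j$ be distinct integers in $[-L,L]$. Then
\[
\sum_{Q<q\leq2Q}\Big|\sum_n\prod_{i=1}^jg(n+l_iq)\Big|\ll_K X^2\|g\|_\infty^{j-1}\|g\|_{K,X},\qquad
\sup_\theta|\widehat g(\theta)|\ll_K X\|g\|_{K,X}.
\]
\end{lemma}

\begin{proof}
Replace the absolute value by a coefficient depending on $q$, and work modulo a prime $N\in(4X,8X]$. No new configurations appear. The $j+1$ forms $n+l_iq$ and $q$ are pairwise linearly independent modulo $N$. The generalized von Neumann inequality \cite[Theorem 2.3]{GW} therefore bounds the sum by $N^2\|g\|_\infty^{j-1}\|g\|_{U^j(\Z/N\Z)}$. The normalized norms on $\Z/N\Z$ increase with $j$, and $\|g\|_{U^K(\Z/N\Z)}\asymp\|g\|_{K,X}$. The same monotonicity, applied to $g(n)e(n\theta)$, gives the second bound.
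\end{proof}

\subsection{The large sieve for prime moduli}

The classical large sieve loses a factor $\log Q$ on prime moduli, and Wolke's version \cite{Wolke} loses $\log\log Q$. We need to know that there is no loss away from the major arcs. Put $R_0=(L\log X)^{30}$. Let $\MM\subset\R/\Z$ be the set of points
\begin{equation}\label{major}
\theta=\frac\ell r+\vartheta,\qquad r\leq R_0,\quad(\ell,r)=1,\quad|\vartheta|\leq\frac{R_0}X,
\end{equation}
and let $\mm$ be its complement. Let $\mathcal N(\theta)$ count the fractions $h/q$, with $Q<q\leq2Q$ prime and $0<h<q$, such that $\|h/q-\theta\|\leq1/X$.

\begin{lemma}\label{farey}
For $\theta\in\mm$ we have $\mathcal N(\theta)\ll Q/(L\log Q)$. For $\theta$ as in \eqref{major}, the same bound holds with an extra factor $r/\varphi(r)$.
\end{lemma}

\begin{proof}
Let $\theta\in\mm$. Each $q$ which occurs does so $O(1)$ times and satisfies $\|q\theta\|\leq2/L$. Fej\'er's kernel gives
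\[
\mathcal N(\theta)\ll\frac Q{L\log Q}+\max_{1\leq j\leq L}\Big|\sum_{\substack{Q<q\leq 2Q\\ q\text{ prime}}}e(jq\theta)\Big| .
\]
Put $R_1=(L\log X)^{20}$. Choose a reduced fraction $\ell/r$ with $r\leq Q/R_1$ and $|j\theta-\ell/r|\leq R_1/(rQ)$. Since $\theta\notin\MM$, we have $r>R_1$. By Vinogradov's estimate \cite[Theorem 13.6]{IK}, the sum over $q$ is $O(Q(L\log X)^{-2})$.

Now let $\theta$ be as in \eqref{major}, and put $\Theta=|\vartheta|+1/X$. Translate $h/q$ by an integer so that it lies within $1/X$ of $\ell/r+\vartheta$. The integer $j=hr-\ell q$ is nonzero, and
\[
|j|\leq2Qr\Theta,\qquad |q\vartheta-j/r|\leq2/L .
\]
Given $j$, the prime $q$ determines $h$. It lies in one class modulo $r$ and in an interval of length $O(1/(L\Theta))$. Since $1/(L\Theta r)\gg X^{1/2}$, the Brun--Titchmarsh inequality leaves $O(1/(L\Theta\varphi(r)\log Q))$ choices for $q$. Summing over $j\neq0$ completes the proof.
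\end{proof}

For $S\subset\R/\Z$ put
\[
\mathcal V(v;S)=\E_q\,\frac1{q^2}\sum_{\substack{0<h<q\\ h/q\in S}}|\widehat v(h/q)|^2 .
\]
By orthogonality, $\E_q\E_b\Delta_v(q,b)^2=\mathcal V(v;\mm)+\mathcal V(v;\MM)$.

\begin{proposition}\label{sieve}
For every real sequence $v$ we have, with absolute implied constants,
\[
\mathcal V(v;\mm)\ll\frac1Q\sum_{n\leq X}v(n)^2,\qquad
\mathcal V(v;\MM)\ll\frac{\log\log R_0}Q\sum_{n\leq X}v(n)^2 .
\]
\end{proposition}

\begin{proof}
The fractions $h/q\in S$ can be divided into $O(\sup_S\mathcal N)$ sets which are $1/X$-separated. Apply the large sieve \cite[Theorem 7.7]{IK} to each set, and then use Lemma \ref{farey}.
\end{proof}

\subsection{Gowers norms of a convolution}

\begin{proposition}\label{raise}
Let $s\geq2$. There are $C,\nu>0$, depending only on $s$, with the following property. Let $2\leq R\leq Y/2$. Let $\alpha,\beta$ be real sequences bounded by $1$ on $[1,Y]$, with $\alpha$ supported on primes in $(R,2R]$. Then
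\[
\|\alpha*\beta\|_{s+1,Y}\ll_s(\log Y)^C\Big(R^{-\nu}+R^C\max_{R<r\leq2R}\|\beta\|_{s,Y/r}^{\nu}\Big).
\]
\end{proposition}

We first prove an exponential sum estimate.

\begin{lemma}\label{lines}
Let $J\geq1$, $C_1=2^J+2$ and $2\leq R\leq Y$. Let $\psi\in\R$ satisfy
\begin{equation}\label{dioph}
\|k\psi\|>R^{C_1}/Y\qquad\text{for all integers }1\leq k\leq R^{C_1}.
\end{equation}
Let $w_1,\dots,w_J$ be integers, let $g_1,\dots,g_J$ be supported in $[1,Y]$, and let $v_r$ have period $r$. If all these functions are bounded by $1$, then
\[
\Sigma:=\sum_{R<r\leq2R}\ \sum_{1\leq n\leq Y}v_r(n)e\Big(\frac{n\psi}r\Big)\prod_{j=1}^Jg_j(n+w_jr)\ll_J YR^{1-2^{-J}} .
\]
\end{lemma}

\begin{proof}
We may assume that $R$ is large. Let $V(n,r)=v_r(n)e(n\psi/r)$ on the range of summation, and $V=0$ elsewhere. The factor $g_j(n+w_jr)$ is constant on lines of direction $\mathbf z_j=(-w_j,1)$, and is nonzero on at most $Y$ such lines. The Cauchy--Schwarz inequality over the lines of direction $\mathbf z_1$ gives
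\[
|\Sigma|^2\leq Y\sum_{|t_1|<R}\ \sum_{n,r}\partial_{t_1\mathbf z_1}\Big(V(n,r)\prod_{j\geq2}g_j(n+w_jr)\Big).
\]
The differenced factors have the same invariance and support properties as before. After $J$ such steps we get
\[
\Big|\frac\Sigma{YR}\Big|^{2^J}\ll\frac1{YR^{J+1}}\sum_{|t_1|,\dots,|t_J|<R}\ \sum_{R<r\leq2R}\Big|\sum_n\partial_{t_1\mathbf z_1}\cdots\partial_{t_J\mathbf z_J}V(n,r)\Big| .
\]
The terms with $t_1\cdots t_J=0$ contribute $O(1/R)$.

Consider any other term. We may assume that $r+\omega\cdot t\in(R,2R]$ for every $\omega\in\{0,1\}^J$. Let $\Pi\leq(2R)^{2^J}$ be the product of these integers. The variable $n$ runs over an interval. The summand is $e(n\psi\lambda)$ times a function of period $\Pi$ bounded by $1$, where
\[
\lambda=\sum_{\omega\in\{0,1\}^J}\frac{(-1)^{|\omega|}}{r+\omega\cdot t}=J!\,t_1\cdots t_J\int_{[0,1]^J}\frac{\mathrm dx}{(r+x\cdot t)^{J+1}}\neq0 .
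\]
Hence $\Pi\lambda$ is a nonzero integer of size at most $R^{C_1}$. We sum a geometric series in each class modulo $\Pi$. By \eqref{dioph}, the sum over $n$ is $\ll\Pi/\|\Pi\lambda\psi\|\ll Y/R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{raise}]
In this proof $\lesssim$ hides a factor $O_s((\log Y)^{O_s(1)})$. Put
\[
g=(\alpha*\beta)\one_{[1,Y]},\qquad M=Y/R,\qquad \beta_r=\beta\one_{[1,Y/r]} .
\]
Then $|g|\lesssim1$. Opening the convolution at one vertex of the cube gives
\[
\|g\|_{U^{s+1}}^{2^{s+1}}=\sum_r\alpha(r)\sum_m\sum_{k\in\Z^{s+1}}\beta_r(m)\prod_{\omega\in\{0,1\}^{s+1}\setminus\{0\}}g(rm+\omega\cdot k).
\]
Write $k_{s+1}=n$, so that $|n|\leq Y$. For $i\leq s$ write $k_i=rh_i+d_i$ with $0\leq d_i<r$. For fixed $r,n,d$, the sum over $m$ and $h$ is a Gowers inner product of $2^s$ functions. Each is $\lesssim1$ and is supported on an interval of length $O(M)$. One of them is
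\[
F_{r,n}(m)=\beta_r(m)g(rm+n).
\]
There are $O(R^{s+1}Y)$ triples $(r,n,d)$. The Gowers--Cauchy--Schwarz and H\"older inequalities give
\begin{equation}\label{step1}
\|g\|_{s+1,Y}^{2^{2s+1}}\lesssim\frac1{RYM^{s+1}}\sum_{R<r\leq2R}\sum_n\|F_{r,n}\|_{U^s}^{2^s}.
\end{equation}
Now
\[
\|F_{r,n}\|_{U^s}^{2^s}=\sum_{h\in\Z^{s-1}}\Big|\sum_m\partial_h\beta_r(m)\,(\partial_{rh}g)(rm+n)\Big|^2 ,
\]
and only $O(M^{s-1})$ tuples $h$ contribute. We split $n$ into classes modulo $r$ and apply Plancherel's formula in each class. This yields
\begin{equation}\label{step2}
\sum_n\|F_{r,n}\|_{U^s}^{2^s}=\sum_h\int_0^1\big|\widehat{\partial_h\beta_r}(\psi)\big|^2\,W_{r,h}(\psi)\dd\psi,
\end{equation}
where
\[
W_{r,h}(\psi)=\sum_{d\bmod r}\Big|\sum_{n\equiv d[r]}\partial_{rh}g(n)\,e\Big(\frac{n\psi}r\Big)\Big|^2\lesssim YM .
\]
Take $J=2^{s-1}$, and divide the integral according to whether $\psi$ satisfies \eqref{dioph}.

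The $\psi$ which fail \eqref{dioph} have measure $O(R^{2C_1}/Y)$. For every $\psi$ we have
\[
\sum_h\big|\widehat{\partial_h\beta_r}(\psi)\big|^2\leq\|\beta_r\|_{U^s}^{2^s},
\]
because the left side is a Gowers inner product of copies of $\beta_r$, two of which are multiplied by a linear phase. These $\psi$ therefore contribute $\lesssim R^{2C_1}\max_r\|\beta\|_{s,Y/r}^{2^s}$ to \eqref{step1}.

Suppose that $\psi$ satisfies \eqref{dioph}. Each inner sum in $W_{r,h}(\psi)$ is $\lesssim M$. For suitable unimodular $v_r$ of period $r$, we thus have
\[
\sum_rW_{r,h}(\psi)\lesssim M\sum_r\sum_nv_r(n)e\Big(\frac{n\psi}r\Big)\prod_{\omega\in\{0,1\}^{s-1}}g\big(n+(\omega\cdot h)r\big)\lesssim MYR^{1-2^{-J}}
\]
by Lemma \ref{lines}. Moreover, $\partial_h\beta_r$ is the restriction of $b_h=\partial_h(\beta\one_{[1,M]})$ to an interval. Hence $|\widehat{\partial_h\beta_r}|$ is at most the convolution on $\R/\Z$ of $|\widehat{b_h}|$ with $\min(M,\|\cdot\|^{-1})$, whatever the value of $r$. By Young's inequality,
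\[
\int_0^1\max_r\big|\widehat{\partial_h\beta_r}(\psi)\big|^2\dd\psi\lesssim M .
\]
So this part of \eqref{step2} contributes $\lesssim R^{-2^{-J}}$ to \eqref{step1}. The proposition follows.
\end{proof}

\section{Distribution of Fourier coefficients in arithmetic progressions}\label{cusp}

We write the proof for $u\in\{a,\tau,\mu\}$, assuming \eqref{hypo} when $u=\mu$, and we drop the subscript from $\sigma_u$, $m_u$ and $\kappa_u$. Only Lemma \ref{inputs} needs a separate argument for $\tau$, which is given in Section \ref{divisor}.

To prove part 1 of the theorems, it suffices to show that $\E_qD_u(q)\to0$ along every sequence of pairs $(X,L)$ such that
\begin{equation}\label{regime}
X\to\infty,\qquad L\geq(\log X)^{\kappa+\eps},\qquad \frac{\log L}{\log X}\to0 .
\end{equation}
We assume \eqref{regime} until that proof is complete. Then $\log X\leq L^{O(1)}$, while any fixed power of $L$ is $X^{o(1)}$. Fix $0<\eta<1$ with $(1-\eta)(\kappa+\eps)>\kappa$, and put
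\[
B=\sigma L^{(1-\eta)/2}.
\]
Unless we say otherwise, implied constants may depend on all the parameters which are fixed as $X\to\infty$.

\subsection{Replacing the sequence}

A \emph{block} is the set $\PP$ of primes in an interval $(L^E,L^{E'}]$, where $0<E<E'$ are fixed. Thus $\sum_{p\in\PP}1/p=O(1)$. We put
\[
\LL(\PP)=\sum_{p\in\PP}\frac{u(p)^2}p,\qquad\alpha_\PP=\frac{u\one_\PP}{\LL(\PP)} .
\]
By Lemma \ref{basic}, $\LL(\PP)=m(1)\log(E'/E)+O_u(1)$. We only consider blocks with $\LL(\PP)\geq2$, so that $|\alpha_\PP|\leq1$.

\begin{lemma}\label{inputs}
The following estimates hold.
\begin{enumerate}
\item Let $\PP_0,\PP_1$ be disjoint blocks whose primes all exceed $P\geq1$, and put $\varpi=(2\alpha_{\PP_0}-\iota)*(2\alpha_{\PP_1}-\iota)$. For $X^{1/2}\leq Y\leq X$ and $\theta\in\R$,
\[
\sum_{n\leq Y}(\varpi*u)(n)e(n\theta)\ll YP^{-1/2}\log X .
\]
\item We have $\mathcal V(u;\MM)=o(\sigma^2L)$.
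\end{enumerate}
\end{lemma}

\begin{proof}[Proof for $u=a$ and $u=\mu$]
The sequence $\varpi$ is bounded and supported on integers of size $X^{o(1)}$, and $P=X^{o(1)}$. Also, for each $q$, only $X^{o(1)}$ fractions $h/q$ lie in $\MM$. Both claims now follow from Lemma \ref{wilton}.
\end{proof}

The particular shape of $\varpi$ matters only for $\tau$, where it cancels the double pole of $\zeta(s)^2$.

\begin{proposition}\label{model}
Fix an integer $K\geq4$ and real numbers $0<\xi<1/10$ and $A\geq1$. For $X$ large there is a real sequence $g$, supported in $[1,X]$, with the following properties.
\begin{enumerate}
\item $\sum_{n\leq X}(g(n)-u(n))^2\leq\xi^2\sigma^2X$.
\item $\|g\|_{K,X}\ll L^{-A}$ and $\|g\|_\infty\ll L^{C_0}$, where $C_0$ does not depend on $A$.
\item We have $|g|\ll F$ and $|g|\ll BG$ for multiplicative functions $0\leq F\leq\tau_3$ and $1\leq G\leq\tau_3$. They satisfy $F(p)=|u(p)|$ and $G(p)=1$ for all $p\leq X$ outside a set on which $\sum1/p\ll\log\log L$.
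\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Put $y=X^{1/\log L}$, which tends to infinity. Write $n=n_0n_1$, where $n_0$ is composed of primes at most $y$ and $n_1$ of primes greater than $y$. Define
\[
\beta(n)=u(n)\one_{|u(n_0)|\leq B}.
\]
For $n\leq X$ we have $\tau(n_1)\leq2^{\log L}\leq L$, and hence $|\beta(n)|\leq B\tau(n_1)\leq BL$.

For $0\leq i<K$, let $\PP_i$ be the block of primes in $(L^{E_i},L^{\Lambda E_i}]$. Write $\LL_i=\LL(\PP_i)$ and $\alpha_i=\alpha_{\PP_i}$. We fix $\Lambda$ so large that $\LL_i\geq20K/\xi^2$, whatever $E_i$ may be. The $E_i$ will be chosen below, subject to $E_{i-1}\geq\Lambda E_i$ and $L^{E_{K-1}}\geq(\log X)^{20}$. In particular the blocks are disjoint. Let $\PP$ be their union. With $\varpi$ as in Lemma \ref{inputs}, put
\[
\alpha=\varpi*\alpha_2*\cdots*\alpha_{K-1},\qquad g=(\alpha*\beta)\one_{[1,X]} .
\]
Let $\chi$ be the indicator function of the integers whose prime factors all lie in $\PP$. Then $|\alpha|\leq4\chi$. Property 3 follows on taking $F=\chi*|u|$, and $G$ the convolution of $\chi$ with $n\mapsto\tau(n_1)$. The exceptional primes lie in $\PP\cup(y,X]$.

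\smallbreak
\emph{Uniformity.} Put $h_2=\varpi*\beta$ and $h_{s+1}=\alpha_s*h_s$ for $2\leq s<K$, so that $g=h_K\one_{[1,X]}$. A convolution with one of the $\alpha_i$ multiplies the supremum on $[1,X]$ by $O(\log X)$. Hence every $h_s$ is $O(L^{C_0})$ on $[1,X]$, with $C_0$ independent of the $E_i$.

Let $u_0$ be the restriction of $u$ to the $y$-smooth integers. Then
\[
\beta=\rho*u,\qquad\rho=\big(u_0\one_{|u_0|\leq B}\big)*u_0^{-1}.
\]
The sequence $\rho$ is supported on $y$-smooth integers, and $|\rho|\leq\tau_4$. Put $z=4E_1/\log y=o(1)$. By Rankin's trick,
\[
\sum_{d>X^{1/4}}\frac{|\rho(d)|}d\leq X^{-z/4}\prod_{p\leq y}(1-p^{z-1})^{-4}\ll L^{-E_1}(\log X)^4 .
\]
We open $h_2=\rho*(\varpi*u)$. For $d\leq X^{1/4}$ we use part 1 of Lemma \ref{inputs} with $P=L^{E_1}$, and for $d>X^{1/4}$ we use $|\varpi*u|\ll\tau_3$. For $X^{3/4}\leq Y\leq X$ this gives
\[
\sup_\theta\Big|\sum_{n\leq Y}h_2(n)e(n\theta)\Big|\ll YL^{-E_1/2}(\log X)^6 .
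\]
Since $\|v\|_{U^2}^4=\int_0^1|\widehat v|^4$, Parseval's identity yields
\begin{equation}\label{base}
\|h_2\|_{2,Y}^4\ll L^{2C_0-E_1}(\log X)^{12}.
\end{equation}

Say that $h_s$ is \emph{$A'$-uniform} if $\|h_s\|_{s,Y}\ll L^{-A'}$ for $XL^{-A'}\leq Y\leq X$. We split $\alpha_s$ dyadically and apply Proposition \ref{raise}. If $h_s$ is $A_s$-uniform and $A_s\geq A_{s+1}+\Lambda E_s+1$, then for $XL^{-A_{s+1}}\leq Y\leq X$ we obtain
\begin{equation}\label{induction}
\|h_{s+1}\|_{s+1,Y}\ll L^{C_0}(\log X)^{C+1}\big(L^{-\nu E_s}+L^{C\Lambda E_s-\nu A_s}\big).
\end{equation}
Set $A_K=A$. For $s=K-1,\dots,2$ in turn, choose first $E_s$ and then $A_s$ so large that the right side of \eqref{induction} is $O(L^{-A_{s+1}})$. Finally choose $E_1$ so large that \eqref{base} makes $h_2$ $A_2$-uniform, and take $E_0=\Lambda E_1$. By induction, $h_K$ is $A$-uniform. This proves property 2.

\smallbreak
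\emph{Mean square.} For fixed $0<t\leq1/2$ we have $|u(n)-\beta(n)|\leq B^{-t}|u(n)||u(n_0)|^t$. Therefore $|\alpha*(u-\beta)|^2\ll B^{-2t}H$, where $H$ is multiplicative and bounded by a power of $\tau$. At primes outside $\PP$, the value $H(p)$ is $|u(p)|^{2+2t}$ if $p\leq y$ and $u(p)^2$ if $p>y$. As $m(1+t)\geq m(1)$, Lemmas \ref{basic} and \ref{henriot} and \eqref{kappa} give
\begin{equation}\label{trunc}
\frac1{\sigma^2X}\sum_{n\leq X}\big(\alpha*(u-\beta)\big)(n)^2\ll\frac{(\log X)^{m(1+t)-1+o(1)}}{\sigma^{2+2t}L^{t(1-\eta)}}\ll\frac{(\log X)^{\kappa t+O(t^2)+o(1)}}{L^{t(1-\eta)}} .
\end{equation}
By the choice of $\eta$, this tends to $0$ if $t$ is small enough.

It remains to compare $\alpha*u$ with $u$. Let $\omega_i(n)$ be the number of primes of $\PP_i$ which divide $n$, and put
\[
w(n)=\prod_{i=0}^1\Big(\frac{2\omega_i(n)}{\LL_i}-1\Big)\prod_{i=2}^{K-1}\frac{\omega_i(n)}{\LL_i}.
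\]
Then $(\alpha*u)(n)=u(n)w(n)$ unless $p^2\mid n$ for some $p\in\PP$. Both sides are $O(\tau(n)^2)$, and the primes of $\PP$ exceed $(\log X)^{20}$. So the exceptional $n$ contribute $o(X)$ to the sum of squares.

Let $d$ be a product of at most $2K$ distinct primes of $\PP$. Then $d=X^{o(1)}$, and separating the $k$ which are not coprime to $d$ gives
\[
\sum_{k\leq X/d}u(dk)^2=u(d)^2\sum_{k\leq X/d}u(k)^2+O\Big(\frac X{d\log X}\Big)=\big(u(d)^2+o(1)\big)\frac{\sigma^2X}d .
\]
Consider the probability measure $u(n)^2/(\sigma^2X)$ on $[1,X]$. Summing over $d$, we find that the joint moments of the $\omega_i$, of order at most two in each variable, agree up to $o(1)$ with those of independent Poisson variables of means $\LL_i$. Consequently
\[
\frac1{\sigma^2X}\sum_{n\leq X}u(n)^2(w(n)-1)^2\leq\prod_{i<K}\Big(1+\frac4{\LL_i}\Big)-1+o(1)\leq\frac{\xi^2}4+o(1).
\]
Together with \eqref{trunc}, this proves property 1.
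\end{proof}

\subsection{Main term}

Fix $\xi$ and an even $K\geq4$. Let $g$ be given by Proposition \ref{model}, with $A$ sufficiently large in terms of $K$, $C_0$ and $\eps$. For a prime $q$ and a class $b$ put
\[
x_n=\frac{g(n)}{\sigma\sqrt{X/q}},\qquad p_j=p_j(q,b)=\sum_{n\equiv b[q]}x_n^j,\qquad v=\frac1{\sigma^2X}\sum_ng(n)^2 .
\]
Then $\E_bp_2=v$ for every $q$, and $(1-\xi)^2\leq v\leq(1+\xi)^2$. Let $N_v$ be a centered Gaussian variable of variance $v$.

\begin{proposition}\label{moments}
For $1\leq j\leq K$ we have $\E_q\big|\E_b\,p_1^j-\E N_v^j\big|\to0$.
\end{proposition}

We begin with the higher power sums.

\begin{lemma}\label{powersums}
For fixed integers $j\geq3$ and $k\geq1$ we have
\[
\E_q\E_b|p_j|^k\to0\qquad\text{and}\qquad\E_q\E_b|p_2-v|^k\to0 .
\]
\end{lemma}

\begin{proof}
By property 3 of $g$, for $j\geq2$,
\[
|x_n|^j\ll L^{-\eta(j-2)/2}\,\frac{F(n)^2G(n)^{j-2}}{\sigma^2L}.
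\]
Integers $n_1<\dots<n_r\leq X$ in one class modulo $q$ are of the form $n_i=n_1+l_iq$, with $O(L^{r-1})$ choices for the $l_i$. Apply Lemma \ref{henriot} to the sum over $n_1$, with $H$ equal to $F^2$ times a fixed power of $G$. By Lemma \ref{basic}, property 3 and $\log\log X\ll\log L$, that sum is $\ll X\sigma^{2r}(\log L)^{O(1)}$. Hence, for any fixed $j_1,\dots,j_r\geq2$,
\[
\E_b\sum_{\substack{n_1,\dots,n_r\equiv b[q]\\ \text{distinct}}}\ \prod_{i=1}^r|x_{n_i}|^{j_i}\ll L^{-\frac\eta2\sum(j_i-2)}(\log L)^{O(1)} .
\]
Expanding the $k$-th power gives
\begin{equation}\label{pj}
\E_b|p_j|^k\ll L^{-\eta k(j-2)/2}(\log L)^{O(1)}\qquad(j\geq2),
\end{equation}
which proves the first claim.

Next we apply Proposition \ref{sieve} to $g^2$, and use \eqref{pj} with $j=4$ and $k=1$. This gives
\[
\E_q\E_b(p_2-v)^2\ll\frac{\log L}{Q\sigma^4L^2}\sum_ng(n)^4\ll L^{-\eta}(\log L)^{O(1)} .
\]
By \eqref{pj}, every moment of $p_2-v$ is at most $(\log L)^{O(1)}$. The second claim follows from the Cauchy--Schwarz inequality applied to $|p_2-v|\cdot|p_2-v|^{k-1}$.
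\end{proof}

\begin{proof}[Proof of Proposition \ref{moments}]
Let $e_j=e_j(q,b)$ be the $j$-th elementary symmetric function of the $x_n$ with $n\equiv b[q]$. Then
\[
j!\,\E_be_j=\frac1q\Big(\frac q{\sigma^2X}\Big)^{j/2}\sum_{l_2,\dots,l_j}\ \sum_ng(n)g(n+l_2q)\cdots g(n+l_jq),
\]
where the $l_i$ are distinct nonzero integers in $[-L,L]$. For $1\leq j\leq K$, Lemma \ref{neumann} and property 2 give
\begin{equation}\label{ej}
\E_q|\E_be_j|\ll L^{j+1+C_0(j-1)-A}\log X\to0 .
\end{equation}

Define monic polynomials $H_j$ by $\sum_jH_j(x)z^j/j!=\exp(xz-vz^2/2)$. They satisfy $\E H_j(N_v)=0$ for $j\geq1$. Newton's identities can be written as
\[
\sum_je_jz^j=\exp\Big(p_1z-\frac{vz^2}2\Big)\exp\Big(-\frac{(p_2-v)z^2}2+\frac{p_3z^3}3-\frac{p_4z^4}4+\cdots\Big).
\]
Thus
\begin{equation}\label{newton}
j!\,e_j=H_j(p_1)+\sum_{i\leq j-2}H_i(p_1)\,T_{i,j},
\end{equation}
where $T_{i,j}$ is a polynomial in $p_2-v,p_3,\dots,p_j$ without constant term. By Lemma \ref{powersums}, every moment of $T_{i,j}$ tends to $0$.

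Put $M_K=\E_q\E_b\,p_1^K$. We take $j=K$ in \eqref{newton}, and use \eqref{ej} and H\"older's inequality. This gives $M_K\ll1+M_K^{1-2/K}$, so $M_K\ll1$. For every $j\leq K$, the sum over $i$ in \eqref{newton} therefore tends to $0$ in $L^1$. By \eqref{ej} we conclude that $\E_q|\E_bH_j(p_1)|\to0$ for $1\leq j\leq K$. It remains to express $x^j$ in terms of $H_0,\dots,H_j$.
\end{proof}

\subsection{Error term}

\begin{proposition}\label{error}
We have $\limsup\E_q\E_b\big(Z_u(q,b)-p_1(q,b)\big)^2\ll\xi^2$, with an absolute implied constant.
\end{proposition}

\begin{proof}
By definition,
\[
Z_u-p_1=\frac{\Delta_{u-g}(q,b)-\widehat g(0)/q}{\sigma\sqrt{X/q}} .
\]
Lemma \ref{neumann} gives $\widehat g(\theta)\ll XL^{-A}$ for all $\theta$, so the term $\widehat g(0)$ is negligible. For each $q$ there are $O(R_0^3)$ fractions $h/q$ in $\MM$. Since $A$ is large, it follows that $\mathcal V(g;\MM)\ll R_0^3L^{2-2A}=o(1)$. By part 2 of Lemma \ref{inputs}, we get $\mathcal V(u-g;\MM)=o(\sigma^2L)$. Finally, Proposition \ref{sieve} and property 1 give $\mathcal V(u-g;\mm)\ll\xi^2\sigma^2L$ with an absolute constant.
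\end{proof}

\subsection{Final computations}\label{final}

\begin{proof}[Proof of part 1 of Theorem \ref{thcusp}, and of Theorem \ref{thmobius}]
Fix $t\in\R$ and put $\phi_q(t)=\E_b\exp(itZ_u(q,b))$. We replace $Z_u$ by $p_1$ using Proposition \ref{error}. We then expand the exponential to order $K-1$, with remainder at most $(tp_1)^K/K!$, and apply Proposition \ref{moments}. Since $v\leq2$, we have $\E N_v^K/K!\leq1/(K/2)!$. Hence
\[
\limsup\,\E_q\big|\phi_q(t)-e^{-t^2/2}\big|\ll(|t|+t^2)\xi+\frac{|t|^K}{(K/2)!},
\]
with an absolute constant. The left side does not depend on $\xi$ or $K$, so it is $0$.

Esseen's inequality gives, for any $T\geq1$,
\[
\E_qD_u(q)\ll\frac1T+\int_{-T}^T\frac{\E_q|\phi_q(t)-e^{-t^2/2}|}{|t|}\dd t .
\]
The integrand is bounded, because $\E_q\E_bZ_u^2\ll1$ by Propositions \ref{moments} and \ref{error}. By dominated convergence, $\limsup\E_qD_u(q)\ll1/T$. Thus $\E_qD_u(q)\to0$ under \eqref{regime}.
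\end{proof}

\begin{proof}[Proof of part 2 of Theorem \ref{thcusp}]
We now drop \eqref{regime} and assume that $2\leq L\leq(\log X)^{\kappa-\eps}$. Put $T=\sigma^2(\log X)^{\kappa-\eps/2}$. Write $u=u'+u''$, where $u'=u\one_{u^2\leq T}$. For the large values,
\[
\E_b|\Delta_{u''}(q,b)|\leq\frac2{q\sqrt T}\sum_{n\leq X}u(n)^2\ll\sigma\sqrt L\,(\log X)^{-\eps/4}.
\]
For the small values, fix $0<t\leq1/2$. By Lemmas \ref{basic} and \ref{henriot} and \eqref{kappa},
\[
\frac1{\sigma^2X}\sum_{n\leq X}u'(n)^2\leq\frac{T^t}{\sigma^2X}\sum_{n\leq X}|u(n)|^{2-2t}\ll(\log X)^{-\eps t/2+O(t^2)+o(1)} .
\]
For small $t$ this is a negative power of $\log X$. Proposition \ref{sieve} loses only a factor $(\log X)^{o(1)}$ in the present range. Hence $\E_q\E_b\Delta_{u'}^2\ll\sigma^2L(\log X)^{-\delta'}$ for some $\delta'>0$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Distribution of the divisor function in arithmetic progressions}\label{divisor}

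We prove Lemma \ref{inputs} for $u=\tau$, under \eqref{regime}. For $(\ell,r)=1$ and $x>0$, the hyperbola method gives the classical estimate
\[
\sum_{n\leq x}\tau(n)e\Big(\frac{\ell n}r\Big)=\frac xr\Big(\log\frac x{r^2}+2\gamma-1\Big)+O\big(r^2(1+x)^{1/2}\big),
\]
where $\gamma$ is Euler's constant. By partial summation, for $x\geq1$,
\begin{equation}\label{tauexp}
\sum_{n\leq x}\tau(n)e\Big(\frac{\ell n}r+\vartheta n\Big)=\frac1r\int_0^x\Big(\log\frac z{r^2}+2\gamma\Big)e(\vartheta z)\dd z+O\big(r^2x^{1/2}(1+|\vartheta|x)\big).
\end{equation}

\subsection{Cancelling the main term}

\begin{proof}[Proof of part 1 of Lemma \ref{inputs} for $\tau$]
For any block we have $\LL(\PP)=4\sum_{p\in\PP}1/p$, and so $\sum_p2\alpha_\PP(p)/p=1$. The Dirichlet polynomial of $\varpi$ therefore has a double zero at $s=1$, that is,
\begin{equation}\label{zero}
\sum_d\frac{\varpi(d)}d=\sum_d\frac{\varpi(d)\log d}d=0 .
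\end{equation}
The sequence $\varpi$ is bounded. It is supported on integers $d\leq D=X^{o(1)}$ composed of primes of $\PP_0\cup\PP_1$. We have to estimate
\[
S=\sum_d\varpi(d)\sum_{n\leq Y/d}\tau(n)e(dn\theta).
\]
Write $\theta=\ell/r+\vartheta$ with $(\ell,r)=1$, $r\leq Y^{9/10}$ and $|\vartheta|\leq r^{-1}Y^{-9/10}$.

Suppose that $r>Y^{1/10}$. The hyperbola method and \cite[Lemma 13.7]{IK} give
\[
S\ll D\sum_{k\leq D\sqrt Y}\min\Big(\frac Yk,\frac1{\|k\theta\|}\Big)\ll D\Big(\frac Yr+D\sqrt Y+r\Big)\log X\ll Y^{19/20},
\]
which is enough since $P=X^{o(1)}$.

Suppose that $r\leq Y^{1/10}$, and put $r_d=r/(r,d)$. By \eqref{tauexp},
\[
S=\int_0^Y\sum_d\frac{\varpi(d)}{dr_d}\Big(\log\frac z{dr_d^2}+2\gamma\Big)e(\vartheta z)\dd z+O(DY^{4/5}).
\]
If $r\leq P$, then $r_d=r$ for every $d$ in the support of $\varpi$, and the integrand vanishes by \eqref{zero}. If $r>P$, we group the $d$ according to $(r,d)$ and obtain
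\[
\sum_d\frac{|\varpi(d)|}{dr_d}\ll\frac{\tau(r)}r\prod_{p\in\PP_0\cup\PP_1}\Big(1-\frac1p\Big)^{-1}\ll P^{-1/2}.
\]
The integral is then $O(YP^{-1/2}\log X)$.
\end{proof}

\subsection{Error term}

\begin{proof}[Proof of part 2 of Lemma \ref{inputs} for $\tau$]
For $\theta$ as in \eqref{major}, we use \eqref{tauexp} and integrate by parts. Since $R_0=X^{o(1)}$, we find
\[
\widehat\tau(\theta)\ll\frac{X\log X}{r(1+X|\vartheta|)} .
\]
Cover the arc around $\ell/r$ by the intervals of radius $1/X$ centered at $\ell/r+k/X$, where $|k|\leq R_0$. By Lemma \ref{farey},
\[
\mathcal V(\tau;\MM)\ll\frac{\log Q}{Q^3}\sum_{r\leq R_0}\varphi(r)\sum_k\frac r{\varphi(r)}\cdot\frac Q{L\log Q}\cdot\frac{X^2(\log X)^2}{r^2(1+k^2)}\ll L(\log X)^2\log R_0 .
\]
This is $o(\sigma^2L)$, because $\sigma^2\asymp(\log X)^3$ and $\log R_0=o(\log X)$.
\end{proof}

\subsection{Final computations}

\begin{proof}[Proof of Theorem \ref{thdivisor}]
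Lemma \ref{inputs} now holds for $u=\tau$. It was the only step of Section \ref{cusp} which used Lemma \ref{wilton}. Propositions \ref{model}, \ref{moments} and \ref{error}, and both arguments of Section \ref{final}, therefore apply to $\tau$ with $\kappa=\kappa_\tau=8\log2-3$.
\end{proof}

\end{document}
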